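\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Absolutely continuous spectrum for the skew shift]{Absolutely continuous spectrum for smooth Schr\"odinger cocycles over a skew shift base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A skew shift base is expected to force positive Lyapunov exponents at every nonzero coupling. We show that this fails for smooth potentials. For every irrational frequency, the golden ratio included, there is a Gevrey function, uniformly as close to the cosine as we please, with the following two properties. Its Lyapunov exponent vanishes somewhere in the spectrum at every small coupling, and it has an interval of purely absolutely continuous spectrum along a sequence of couplings tending to zero. The construction works over every aperiodic base, and it yields Bernoulli potentials with absolutely continuous spectrum. For the cosine itself we show that the exponent cannot vanish on an interval at any nonzero coupling. Its positivity at all energies remains open.
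\end{abstract}

\maketitle

\section{Introduction}

How much randomness does a one-dimensional medium need in order to stop waves? For ergodic Schr\"odinger operators this is a question about the positivity of a Lyapunov exponent. At weak coupling the answer is known at the two extremes: independent potentials have positive exponents, while smooth quasi-periodic potentials with Diophantine frequencies conduct. The skew shift is the standard test case between them.

Let $T$ be a homeomorphism of a compact metric space $X$ with an ergodic probability measure $\mu$, and let $f:X\to\R$ be continuous. For $p\in X$ consider
\[
(H_{\lambda,p}\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda f(T^np)\psi_n,\qquad n\in\Z .
\]
The equation $H_{\lambda,p}\psi=E\psi$ has the transfer matrices and Lyapunov exponent
\[
M_n(p;\lambda,E)=\prod_{j=n}^1\begin{bmatrix}E-\lambda f(T^jp)&-1\\1&0\end{bmatrix},
\qquad
L(\lambda,E)=\lim_{n\to\infty}\frac1n\int_X\log\|M_n\|\,d\mu .
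\]
We call the cocycle \emph{bounded} at $(\lambda,E)$ if $\sup_{n,p}\|M_n(p;\lambda,E)\|<\infty$. Then $L(\lambda,E)=0$, and $E$ lies in the spectrum of every $H_{\lambda,p}$. If the cocycle is bounded for all $E$ in an open interval, subordinacy theory shows that every $H_{\lambda,p}$ has purely absolutely continuous spectrum there, see \cite{Gi,S2}.

The skew shift with irrational frequency $\omega$ is the uniquely ergodic map
\begin{equation}\label{eq:skew}
T(x,y)=(x+y,y+\omega),\qquad T^n(x,y)=\big(x+ny+\tfrac{n(n-1)}2\omega,\ y+n\omega\big)
\end{equation}
of $\T^2=(\R/\Z)^2$. For $f=2\cos(2\pi x)$, Herman's bound \cite{Her} gives $L\ge\log\lambda$, and it is conjectured that $L>0$ for all $\lambda>0$ and all $E$, see \cite[Chapter 15]{B1}. The usual explanation is that $n^2\omega$ behaves like a random sequence. This explanation refers only to the base, and accordingly Han, Lemm and Schlag \cite{HLS} formulate the expectation for every analytic $f$ with $\partial_xf\not\equiv0$.

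For large $\lambda$, positivity and localization were proved in \cite{BGS}, and in \cite{Kl} for Gevrey functions satisfying a transversality condition. For small $\lambda$, Bourgain \cite{B2} obtained some point spectrum for a small set of frequencies. The paper \cite{HLS} reduces positivity for the golden ratio and $\lambda\in[\frac12,1]$ to three finite-size conditions, and further evidence is given in \cite{HLS2,KL}. Shi and Wen \cite{SW} recently proved localization at all couplings for a related model that comes from the kicked rotor. A generic continuous $f$ has Cantor spectrum \cite{ABD} and no absolutely continuous spectrum \cite{AD}. As far as we know, absolutely continuous spectrum had not been found for any continuous $f$ that depends on $x$.

In this paper we show that the randomness of the skew shift does not suffice. Write $f\in G^s(\T^2)$ if $|\hat f(k,l)|\le C\exp(-c(|k|+|l|)^{1/s})$ for some $C,c>0$. Such Gevrey functions are $C^\infty$.

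\begin{thm}\label{thm:main}
Consider the skew shift \eqref{eq:skew} with any irrational $\omega$. Let $g$ be a real trigonometric polynomial on $\T^2$, for instance $g=2\cos(2\pi x)$. Let $s>4$ and $\delta>0$. Then there are $\lambda_0>0$ and a real function $f\in G^s(\T^2)$ with $\|f-g\|_\infty<\delta$ for which the following hold:
\begin{enumerate}[label=(\roman*).]
\item For every $\lambda\in(0,\lambda_0]$ there is an energy $E$ at which the cocycle is bounded. In particular $L(\lambda,E)=0$.
\item There are couplings $\lambda_0>\lambda_1>\cdots\to0$ and nonempty open intervals $I_j$ such that the cocycle is bounded at $(\lambda_j,E)$ for all $E\in I_j$. Hence, for every $p\in\T^2$, the spectrum of $H_{\lambda_j,p}$ contains $I_j$ and is purely absolutely continuous there.
\end{enumerate}
If $\omega$ has bounded partial quotients, as the golden ratio does, then $\|f-g\|_\infty$ can be replaced by $\|f-g\|_{C^\gamma}$ for any given $0<\gamma<\frac12$.
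\end{thm}

\begin{rmk}\label{rmk:main}
\begin{enumerate}[label=(\roman*).]
\item For $g=2\cos(2\pi x)$ and $\delta<1$ we have $\partial_xf\not\equiv0$, so the potential is not almost periodic. The function $f$ will also depend on $y$.
\item A zero of $L$ at a single pair $(\lambda,E)$ is easy to arrange, by prescribing a positive solution $\psi_n=\phi(T^np)$ and solving for $f$. In the theorem one function $f$ serves a whole interval of couplings, and whole intervals of energies.
\item Our method cannot produce an analytic $f$. It starts from a function whose spectral measure under $T$ vanishes on an arc. If $f$ is analytic, the correlations of $f-\int f\,dx$ decay exponentially, and such an arc exists only if $\partial_xf\equiv0$.
\end{enumerate}
\end{rmk}

The skew shift enters only in the estimates on the smoothness of $f$ and on its distance to $g$. The construction itself applies to any base, and the absolutely continuous spectrum can cover almost half of the free band.

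\begin{thm}\label{thm:main2}
Let $(X,\mu,T)$ be as above, with $\mu$ non-atomic. Let $I$ be an open interval with closure in $(0,2)$, and let $\delta>0$. Then there is $f\in C(X)$, not $\mu$-a.e.\ constant and with $\|f\|_\infty<\delta$, such that the cocycle is bounded at $(1,E)$ for all $E\in I$. Hence every $H_{1,p}$ has purely absolutely continuous spectrum filling $I$. For the skew shift and any $s>4$, one can take $f\in G^s(\T^2)$ with $\partial_xf\not\equiv0$.
\end{thm}

Factors of Bernoulli shifts are Bernoulli \cite{Or}. Thus \emph{a bounded stationary potential can be Bernoulli, hence mixing and of positive entropy, and still have absolutely continuous spectrum}. The Kotani--Last conjecture asserted that absolutely continuous spectrum forces almost periodicity. Avila \cite{Av} disproved it with weakly mixing potentials. Further counterexamples, for Jacobi matrices and in the continuum, are in \cite{VY,DY}. In those works the dynamics is produced along with the operator, whereas here it is prescribed. We know of no earlier mixing example among discrete Schr\"odinger operators. Over a full shift with a Bernoulli measure our $f$ cannot be H\"older continuous, by \cite{ADZ}.

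Our last result shows that the cosine, although it is a limit of the functions in Theorem~\ref{thm:main}, never has property (ii).

\begin{thm}\label{thm:main3}
Consider the skew shift with any irrational $\omega$. Let $f$ be a real trigonometric polynomial with $\partial_xf\not\equiv0$, and let $\lambda\ne0$. Then $\{E:L(\lambda,E)>0\}$ has positive Lebesgue measure in every nonempty open interval.
\end{thm}

We do not settle the conjecture for the cosine. Theorem~\ref{thm:main3} still allows $L$ to vanish on a set with empty interior, even one of positive measure. What Theorem~\ref{thm:main} shows is that a proof of the conjecture must use more than the dynamics of $T$ and the smoothness of $f$.

\smallskip

Our starting point is an observation of Izrailev and Krokhin \cite{IK}. To second order in $\lambda$, the exponent at $E=2\cos(\theta/2)$ vanishes if the power spectrum of the potential vanishes at $\theta$. Higher orders in general destroy this effect \cite{Te}. We construct a nonlinear correction of the potential that makes it exact. Random reflectionless potentials are also familiar, in the continuum, from the theory of soliton gases \cite{EKMV}, but we use no inverse spectral theory. Instead we extend the Riccati equation from an arc of values of $\theta$ to the whole circle, and we treat the potential as an unknown. We solve the extended equation by analytic approximation in the manner of Moser \cite{Mo}. As in \cite{Her,AK}, a complex rotation angle supplies the hyperbolicity. Theorem~\ref{thm:main3} combines Kotani theory on an interval, used much as in \cite{AJ}, with the action of the shear on complex phases.

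\section{Division Lemma}\label{sec:division}

The linear problem behind our construction is a cohomological equation that has to be solved for all rotation angles $\theta$ at once. This is possible after subtracting one constant at each site. The essential feature of the next lemma is that its smallness condition does not depend on the width of the strip.

\begin{defn}
For $0<h\le1$ let $S_h=\{\theta\in\C/2\pi\Z:|\Im\theta|\le h\}$, with boundary circles $\Gamma_\pm=\{\Im\theta=\pm h\}$. Let $\mathcal O_h$ be the space of continuous functions on $S_h$ that are holomorphic inside, with the supremum norm $\|\cdot\|_h$. Let $\mathcal X_h=\ell^\infty(\Z;\mathcal O_h)$ and $\ell^\infty=\ell^\infty(\Z;\C)$. Products carry the maximum norm. For $\phi$ holomorphic near $S_h$ put $|\phi|_{3,h}=\max_{0\le r\le3}\|\phi^{(r)}\|_h$. The mean of $\phi\in\mathcal O_h$ over a horizontal circle does not depend on the circle, and is denoted by $\langle\phi\rangle$.
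\end{defn}

\begin{lm}\label{lm:division}
There are absolute constants $\delta_0\in(0,1)$ and $C_0$ with the following property. Let $a_n,b_n$, $n\in\Z$, be holomorphic near $S_h$, and assume that
\begin{gather}
|a_n|_{3,h}\le\delta_0,\qquad |b_n|_{3,h}\le\delta_0,\label{eq:H1}\\
\Big|\Re\sum_{j=n}^{m-1}a_j(\theta)\Big|\le1+\frac h2(m-n)\qquad(n<m,\ \theta\in S_h).\label{eq:H2}
\end{gather}
Then the operator $\mathcal L:\mathcal X_h\times\ell^\infty\to\mathcal X_h$ given by
\[
\mathcal L(\eta,w)_n=e^{i\theta+a_n}\eta_{n+1}-\eta_n-(1+b_n)w_n
\]
is invertible, and $\|\mathcal L^{-1}\|\le C_0h^{-2}$.
\end{lm}

\begin{cor}\label{cor:weights}
Assume \eqref{eq:H1} with $\delta_0/2$ in place of $\delta_0$, and \eqref{eq:H2} with $h/4$ in place of $h/2$. If $\mathcal L(\eta,w)=g$, then
\[
|w_0|\le C_0h^{-2}\sup_n e^{-\delta_0h|n|/4}\|g_n\|_h .
\]
\end{cor}

\begin{proof}
Multiply $\eta_n,w_n,g_n$ by $e^{-\delta_0h|n|/4}$. The new sequences solve the same equation with $a_n$ replaced by $a_n\pm\delta_0h/4$, and Lemma~\ref{lm:division} applies.
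\end{proof}

\subsection*{Proof of Lemma \ref{lm:division}}
We first prove an a priori estimate. Put $\Psi_{n,m}=\sum_{j=n}^{m-1}(i\theta+a_j)$ for $m\ge n$, and $\Psi_{n,m}=-\Psi_{m,n}$ for $m<n$. The functions $P_{n,m}=\exp\Psi_{n,m}$ are periodic. By \eqref{eq:H2},
\begin{equation}\label{eq:Pdecay}
|P_{n,m}|\le e^{1-h|m-n|/2}\quad\text{on }\Gamma_+\text{ if }m\ge n,\quad\text{and on }\Gamma_-\text{ if }m\le n.
\end{equation}
In particular $|\langle P_{n,m}\phi\rangle|\le e^{1-h|m-n|/2}\|\phi\|_h$ for every $\phi\in\mathcal O_h$.

Suppose that $\mathcal L(\eta,w)=g$. Multiplying the $m$-th equation by $P_{n,m}$ gives
\begin{equation}\label{eq:telescope}
P_{n,m+1}\eta_{m+1}-P_{n,m}\eta_m=P_{n,m}\big(g_m+(1+b_m)w_m\big).
\end{equation}
Take means and sum over $m\in\Z$. The left side telescopes to zero, so
\begin{equation}\label{eq:gram}
\sum_mG_{nm}w_m=-\sum_m\langle P_{n,m}g_m\rangle,\qquad G_{nm}:=\langle(1+b_m)P_{n,m}\rangle .
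\end{equation}
The right side is bounded by $Ch^{-1}\|g\|$. Clearly $|G_{nn}-1|\le\delta_0$. For $m\ne n$ we have $\Psi_{n,m}'=i(m-n)(1+c)$, where $ic$ is an average of some of the $a_j'$. Thus $|c|,|c'|,|c''|\le\delta_0$. Two integrations by parts give
\[
G_{nm}=-\frac1{(m-n)^2}\Big\langle P_{n,m}\Big(\frac1{1+c}\Big(\frac{1+b_m}{1+c}\Big)'\Big)'\Big\rangle,
\qquad |G_{nm}|\le\frac{C\delta_0}{(m-n)^2}.
\]
We fix $\delta_0$ so small that $\|G-\mathrm{Id}\|\le\frac12$ on $\ell^\infty$. Then \eqref{eq:gram} yields $\|w\|\le Ch^{-1}\|g\|$. Next, sum \eqref{eq:telescope} over $m\ge n$ on $\Gamma_+$, and over $m<n$ on $\Gamma_-$. By \eqref{eq:Pdecay} we get $|\eta_n|\le Ch^{-1}(\|g\|+\|w\|)$ on both circles. The maximum principle now gives
\begin{equation}\label{eq:apriori}
\|(\eta,w)\|\le C_0h^{-2}\|\mathcal L(\eta,w)\| .
\end{equation}

It remains to prove surjectivity. For $0\le t\le1$ the coefficients $ta_n,tb_n$ also satisfy \eqref{eq:H1} and \eqref{eq:H2}. They define a norm continuous path of operators obeying \eqref{eq:apriori}. By the method of continuity, it suffices to treat $a_n=b_n=0$.

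Let $\Pi_{\ge j}$ and $\Pi_{<j}$ be the projections onto the modes $e^{ik\theta}$ with $k\ge j$ and $k<j$. Put
\[
\eta_n=\sum_{j\ge1}e^{-ij\theta}\,\Pi_{\ge j}\,g_{n-j}-\sum_{j\ge0}e^{ij\theta}\,\Pi_{<-j}\,g_{n+j},
\qquad w_n=-\sum_{j\in\Z}\hat g_{n+j}(-j).
\]
If $\|\phi\|_h\le1$, then $|\hat\phi(k)|\le e^{-h|k|}$. Hence $|\Pi_{\ge j}\phi|\le C_he^{-2hj}$ on $\Gamma_+$, and $|\Pi_{\ge j}\phi|=|\phi-\Pi_{<j}\phi|\le C_h+j$ on $\Gamma_-$. So the $j$-th term of the first series has norm at most $C_h(1+j)e^{-hj}\|g\|$ in $\mathcal O_h$. The second series is symmetric, and therefore $(\eta,w)\in\mathcal X_h\times\ell^\infty$. Finally,
\[
\hat\eta_{n+1}(k-1)-\hat\eta_n(k)=\hat g_n(k)+w_n\delta_{k0}
\]
for all $n$ and $k$, which is the required equation. \qed

\section{The Riccati equation}\label{sec:riccati}

We write the projective action of the transfer matrices in coordinates adapted to the free waves $e^{\pm in\theta/2}$. The coordinates are scaled so that nothing degenerates when the coupling vanishes. For complex $\xi,W,\kappa$ define
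\begin{equation}\label{eq:F}
D=1+i\kappa W(1-i\kappa\xi),\qquad
F(\xi,W,\kappa)=\frac{\xi+W(1-i\kappa\xi)}D=\xi+\frac{W(1-i\kappa\xi)^2}{D}.
\end{equation}
Direct computation gives
\begin{equation}\label{eq:dF}
\partial_\xi F=D^{-2},\qquad\partial_WF=(1-i\kappa\xi)^2D^{-2},
\end{equation}
as well as
\begin{equation}\label{eq:flux}
|D|^2\,(1-\kappa^2|F|^2)=1-\kappa^2|\xi|^2\qquad\text{if }\kappa,W\in\R .
\end{equation}

\begin{lm}\label{lm:bounded}
Let $0<\theta<2\pi$, $\kappa\in\R$ and $v\in\R^\Z$. Suppose that $\xi\in\C^\Z$ satisfies
\[
e^{i\theta}\xi_{n+1}=F(\xi_n,v_n,\kappa),\qquad|\kappa\xi_n|\le\tfrac12\qquad(n\in\Z).
\]
Put $E=2\cos(\theta/2)$ and $\lambda=2\kappa\sin(\theta/2)$. Then all transfer matrices of the potential $\lambda v$ at energy $E$ have norm at most $6/\sin(\theta/2)$.
\end{lm}

\begin{proof}
Let $z=e^{i\theta/2}$, and let $D_n$ be the value of $D$ at $(\xi_n,v_n,\kappa)$. Define
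\[
\psi_0^+=(1-\kappa^2|\xi_0|^2)^{-1/2},\quad\psi^+_{n+1}=zD_n\psi_n^+,\quad\psi_n^-=-i\kappa\xi_n\psi_n^+,\quad\psi_n=\psi_n^++\psi_n^- .
\]
By \eqref{eq:flux}, $|\psi_n^+|^2-|\psi_n^-|^2=1$ for all $n$, and so $|\psi_n|^2\le3$. By \eqref{eq:F},
\[
\psi_{n+1}^+=z(\psi_n^++i\kappa v_n\psi_n),\qquad\psi_{n+1}^-=\bar z(\psi_n^--i\kappa v_n\psi_n).
\]
It follows that
\[
\psi_{n+1}=z\psi_n^++\bar z\psi_n^--\lambda v_n\psi_n,\qquad\psi_{n-1}=\bar z\psi_n^++z\psi_n^- .
\]
Adding these, we see that $\psi$ solves the eigenvalue equation. The second identity also gives $\Im(\psi_n\bar\psi_{n-1})=\sin(\theta/2)$. The fundamental matrices formed from $\psi$ and $\bar\psi$ therefore have norm at most $\sqrt{12}$ and determinant of modulus $2\sin(\theta/2)$. The claim follows.
\end{proof}

\section{Multi-scale construction}\label{sec:MS}

We want to solve the equation of Lemma~\ref{lm:bounded} for an arc of values of $\theta$, with a single sequence $v$. Given a small sequence $u$ and functions $\kappa,\beta$ on $\R/2\pi\Z$, we solve instead
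\begin{equation}\label{eq:model}
e^{i\theta}\xi_{n+1}(\theta)=F\big(\xi_n(\theta),\,v_n-\beta(\theta)u_n,\,\kappa(\theta)\big)\qquad\text{for all }\theta\in\R/2\pi\Z,
\end{equation}
with unknowns $\xi$ and $v$. Wherever $\beta$ vanishes, this is the original equation.

\begin{defn}
For $0<\alpha<1$, let $\mathcal G_\alpha$ be the Banach space of real functions $\phi$ on $\R/2\pi\Z$ with $\sum_k|\hat\phi(k)|e^{|k|^\alpha}<\infty$. For $\eps>0$ and $j\ge0$ put
\[
h_j=2^{-j},\qquad B_\eps=[-\eps,\eps]^\Z,\qquad\mathcal U_j=\{u\in\ell^\infty:\operatorname{dist}(u,B_\eps)<\eps h_j\}.
\]
\end{defn}

The space $\mathcal G_\alpha$ contains all real Gevrey functions of a fixed order in $(1,1/\alpha)$. By a \emph{bump function} we always mean a compactly supported function of that class with values in $[0,1]$.

\begin{prop}\label{prop:main}
Let $\kappa,\beta\in\mathcal G_\alpha$, with $\kappa$ odd and $\beta$ even. There are $\eps_0,C,c>0$, depending only on $\alpha,\kappa,\beta$, such that for $0<\eps\le\eps_0$ there is a map $\Phi:B_\eps\to\ell^\infty(\Z;\R)$ that commutes with the shift and has the following properties:
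\begin{enumerate}[label=(\roman*).]
\item $\big|\Phi(u)_n-\sum_m\hat\beta(n-m)u_m\big|\le C\eps^2$.
\item If $0<\theta<2\pi$ and $\beta(\theta)=0$, then the transfer matrices of the potential $2\kappa(\theta)\sin(\theta/2)\,\Phi(u)$ at energy $2\cos(\theta/2)$ have norm at most $6/\sin(\theta/2)$.
\item There are holomorphic maps $\Phi^j:\mathcal U_j\to\ell^\infty$ with $\|\Phi^j\|\le C\eps$ such that, for $u,u'\in B_\eps$,
\begin{gather*}
\|\Phi(u)-\Phi^j(u)\|\le C\eps\exp(-ch_j^{-\alpha}),\\
|\Phi^j(u)_0-\Phi^j(u')_0|\le Ch_j^{-2}\sup_ne^{-ch_j|n|}|u_n-u_n'| .
\end{gather*}
In particular, $u\mapsto\Phi(u)_0$ is continuous in the product topology.
\end{enumerate}
\end{prop}

The rest of this section contains the proof.

\subsection{Inductive scheme}
Put $\kappa_0=\beta_0=0$. For $j\ge1$, let $\kappa_j,\beta_j$ be the Fourier partial sums over $|k|\le2^j$. They are real on the real axis and have the parities of $\kappa,\beta$. With $\sigma_j=\exp(-2^{(j-1)\alpha})$, there is a constant $K$ such that
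\begin{equation}\label{eq:approx}
|\kappa_j|_{3,h_j}+|\beta_j|_{3,h_j}\le K,\qquad
\|\kappa_j-\kappa_{j-1}\|_{h_j}+\|\beta_j-\beta_{j-1}\|_{h_j}\le K\sigma_j .
\end{equation}
For small $Y=(\xi,v)\in\mathcal X_{h_j}\times\ell^\infty$ put
\[
\mathcal F_j(Y,u)_n=e^{i\theta}\xi_{n+1}-F(\xi_n,\,v_n-\beta_ju_n,\,\kappa_j).
\]
Let $\phi^\dagger(\theta)=\overline{\phi(-\bar\theta)}$ and $Y^\dagger=(\xi^\dagger,\bar v)$. The functions $e^{i\theta}$, $i\kappa_j$ and $\beta_j$ are fixed by $\dagger$. Hence $\mathcal F_j(Y^\dagger,u)=\mathcal F_j(Y,u)^\dagger$ for real $u$. Finally, set
\[
r_j=16C_0K\eps\,h_j^{-2}\sigma_j .
\]

We construct holomorphic maps $Y^j=(\xi^j,v^j):\mathcal U_j\to\mathcal X_{h_j}\times\ell^\infty$ such that
\begin{enumerate}[label=(\alph*).]
\item $\mathcal F_j(Y^j(u),u)=0$,
\item $\|Y^j(u)-Y^{j-1}(u)\|\le r_j$ in $\mathcal X_{h_j}\times\ell^\infty$, if $j\ge1$,
\item $Y^j$ commutes with the shift, and $Y^j(u)^\dagger=Y^j(u)$ for $u\in B_\eps$.
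\end{enumerate}
We start from $Y^0=0$. Assume that $Y^0,\dots,Y^j$ have been constructed. Below, the constants $C$ and the smallness conditions on $\eps$ depend only on $K$ and $\alpha$.

\subsection{The linearized equation}
Write $h=h_{j+1}$. By (b) and Cauchy's estimates,
\begin{equation}\label{eq:C3}
|\xi_n^j|_{3,h}+|v_n^j|\le C\sum_{1\le i\le j}h_i^{-3}r_i\le C\eps\qquad\text{on }\mathcal U_j .
\end{equation}
Let $u=u^0+u^1\in\mathcal U_j$, with $u^0\in B_\eps$ and $\|u^1\|<\eps h_j$. For $1\le i\le j$, the function $t\mapsto(Y^i-Y^{i-1})(u^0+tu^1)$ is holomorphic and bounded by $r_i$ for $|t|\le h_i/h_j$. The Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
\|Y^j(u)-Y^j(u^0)\|\le\sum_{1\le i\le j}2r_i\,h_j/h_i\le C\eps h .
\end{equation}

Let $\Lambda$ be the derivative of $\mathcal F_j$ in $Y$ at $(Y^j(u),u)$, acting on $\mathcal X_h\times\ell^\infty$. By \eqref{eq:dF},
\[
\Lambda(\eta,w)_n=D_n^{-2}\mathcal L(\eta,w)_n,\qquad a_n=2\log D_n,\quad1+b_n=(1-i\kappa_j\xi_n^j)^2,
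\]
where $D_n$ is the value of $D$ at $(\xi_n^j,v_n^j-\beta_ju_n,\kappa_j)$. From \eqref{eq:approx} and \eqref{eq:C3} we get $|a_n|_{3,h}+|b_n|_{3,h}\le C\eps$.

Suppose first that $u=u^0$ and that $\theta$ is real. Then $v^j$ is real by (c), so (a) and \eqref{eq:flux} give
\[
\Re\sum_{k=n}^{m-1}a_k=\log\frac{1-\kappa_j^2|\xi_n^j|^2}{1-\kappa_j^2|\xi_m^j|^2}\in[-1,1].
\]
Passing to $\theta\in S_h$ and from $u^0$ to $u$ changes each $a_k$ by at most $C\eps h$, by the bound on $a_k'$ and by \eqref{eq:schwarz}. For small $\eps$ the hypotheses of Corollary~\ref{cor:weights} therefore hold at every $u\in\mathcal U_j$. In particular, $\Lambda$ is invertible and
\begin{equation}\label{eq:inverse}
\|\Lambda^{-1}\|\le2C_0h^{-2}.
\end{equation}

Differentiating (a) in a direction $\dot u\in\ell^\infty$ gives $\mathcal L(\dot\xi,\dot v)_n=-(1+b_n)\beta_j\dot u_n$. We apply Corollary~\ref{cor:weights} and integrate along a segment. This yields
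\begin{equation}\label{eq:local}
|v_0^j(u)-v_0^j(u')|\le Ch^{-2}\sup_ne^{-\delta_0h|n|/4}|u_n-u_n'|\qquad(u,u'\in B_\eps).
\end{equation}

\subsection{The next scale}
Let $u\in\mathcal U_{j+1}$, so that $\|u\|\le2\eps$. Let $\mathcal B$ be the closed ball of radius $r_{j+1}$ around $Y^j(u)$ in $\mathcal X_h\times\ell^\infty$. All arguments of $F$ that occur below satisfy $|\kappa|\le K$ and $|\xi|,|W|\le C\eps$. In this range, \eqref{eq:F} and \eqref{eq:dF} show that
\[
|\partial_WF|\le2,\qquad|\partial_\kappa F|\le C\eps^2\le\eps,\qquad|\partial_\kappa\partial_\xi F|+|\partial_\kappa\partial_WF|\le C\eps,
\]
and that the second derivatives in $(\xi,W)$ are bounded by $C$. Using (a) and \eqref{eq:approx}, we obtain
\[
\|\mathcal F_{j+1}(Y^j(u),u)\|\le4K\eps\sigma_{j+1},\qquad
\sup_{Y\in\mathcal B}\|\partial_Y\mathcal F_{j+1}(Y,u)-\Lambda\|\le C\eps h^{-2}\sigma_{j+1}.
\]
By \eqref{eq:inverse}, the map $Y\mapsto Y-\Lambda^{-1}\mathcal F_{j+1}(Y,u)$ moves the center of $\mathcal B$ by at most $r_{j+1}/2$. Its Lipschitz constant on $\mathcal B$ is at most $C\eps h_{j+1}^{-4}\sigma_{j+1}$. For small $\eps$ this is below $\frac12$, uniformly in $j$.

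Hence $\mathcal F_{j+1}(\cdot,u)$ has exactly one zero $Y^{j+1}(u)$ in $\mathcal B$. It is holomorphic in $u$, as a uniform limit of holomorphic iterates. Properties (a) and (b) hold by construction, and (c) follows from uniqueness. This completes the induction.

\subsection*{Proof of Proposition \ref{prop:main}}
Put $\Phi^j=v^j$, and $\Phi=\lim_jv^j$ on $B_\eps$. By (c), $\Phi$ is real and commutes with the shift. Part (iii) follows from (b) and \eqref{eq:local}.

Fix $u\in B_\eps$ and write $v=\Phi(u)$. By (b) and Cauchy's estimates, $\xi_n^j$ converges in $C^3(\R/2\pi\Z)$ to a function $\xi_n$ with $\|\xi_n\|_{C^3}\le C\eps$. The limit satisfies \eqref{eq:model}, and so Lemma~\ref{lm:bounded} gives (ii).

By \eqref{eq:F} and \eqref{eq:model},
\[
e^{i\theta}\xi_{m+1}-\xi_m=v_m-\beta u_m+\varrho_m,\qquad\|\varrho_m\|_{C^2}\le C\eps^2 .
\]
Multiply by $e^{i(m-n)\theta}$, average in $\theta$, and sum over $m$. The left side telescopes to zero. Since $|\hat\varrho_m(k)|\le C\eps^2(1+k^2)^{-1}$, we obtain (i). \qed

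\section{Sampling along skew-shift orbits}\label{sec:sampling}

In this section $T$ is the skew shift and $g$ is a real trigonometric polynomial. We apply $\Phi$ to the values of $g$ along an orbit. The first lemma shows that the outcome is a Gevrey function, and the second compares its leading term with $g$. For $\beta\in\mathcal G_\alpha$ write
\[
\beta(T)g=\sum_n\hat\beta(n)\,g\circ T^n .
\]

\begin{lm}\label{lm:gevrey}
Let $\kappa,\beta$ be as in Proposition~\ref{prop:main}. For small $\lambda_0>0$ take $\eps=\lambda_0(1+\|g\|_\infty)$, and define
\begin{equation}\label{eq:deff}
u(p)=\big(\lambda_0g(T^np)\big)_{n\in\Z},\qquad f(p)=\lambda_0^{-1}\Phi(u(p))_0 .
\end{equation}
Then $f\in G^s(\T^2)$ with $s=2+2/\alpha$. Moreover, $f\to\beta(T)g$ in $C^\infty(\T^2)$ as $\lambda_0\to0$.
\end{lm}

\begin{proof}
All constants in this proof are independent of $\lambda_0$. Let $h=h_j$ and $N=\lceil h^{-1-\alpha}\rceil$. Let $u^N(p)$ be $u(p)$ with the entries $|n|>N$ replaced by zero, and put $f_j(p)=\lambda_0^{-1}\Phi^j(u^N(p))_0$. Proposition~\ref{prop:main}(iii) gives
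\[
\|f-f_j\|_{L^\infty(\T^2)}\le C\exp(-ch^{-\alpha}).
\]
By \eqref{eq:skew}, we have $u^N(p)\in\mathcal U_j$ for all complex $p=(x,y)$ with $|\Im x|,|\Im y|\le ch/N$. So $f_j$ is holomorphic and bounded by $C$ there. Shifting contours, we find
\[
|\hat f(k,l)|\le C\exp(-ch^{-\alpha})+C\exp\big(-ch^{2+\alpha}(|k|+|l|)\big).
\]
Choose $h$ comparable to $(1+|k|+|l|)^{-1/(2+2\alpha)}$. This proves the Gevrey bound, uniformly in $\lambda_0$. By Proposition~\ref{prop:main}(i), $\|f-\beta(T)g\|_\infty\le C\lambda_0$. The two facts together imply convergence in $C^\infty$.
\end{proof}

Fix $\theta_0\in(0,\pi)$ outside $2\pi(\Z+\omega\Z)$. Fix an even bump function $\chi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For large $N$ define the even function $\chi_N\in\mathcal G_\alpha$ by
\begin{equation}\label{eq:chiN}
\chi_N(\theta)=\chi(N(\theta-\theta_0))+\chi(N(\theta+\theta_0)),\qquad|\theta|\le\pi .
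\end{equation}

\begin{lm}\label{lm:weyl}
We have $\|\chi_N(T)g\|_\infty\to0$ as $N\to\infty$. If $\omega$ has bounded partial quotients, then $\|\chi_N(T)g\|_{C^\gamma}\le CN^{\gamma-1/2}$ for $0<\gamma<1$.
\end{lm}

\begin{proof}
Write $e(t)=e^{2\pi it}$. By linearity we may take $g=e(kx+ly)$. If $k=0$, then $\chi_N(T)g=\chi_N(2\pi l\omega)g$, which vanishes for large $N$.

Let $k\ne0$, and set
\[
S(M)=\sup_{t\in\R}\Big|\sum_{n=1}^Me(k\omega n^2/2+tn)\Big| .
\]
Weyl differencing gives $S(M)=o(M)$. For bounded partial quotients, $S(M)\le C\sqrt M$ by Hardy and Littlewood \cite{HL}. We have $\hat\chi_N(n)=2N^{-1}\phi(n/N)\cos(n\theta_0)$ with a fixed Schwartz function $\phi$. By \eqref{eq:skew} and summation by parts,
\[
\|\chi_N(T)g\|_\infty\le\frac CN+\frac C{N^2}\sum_{M\ge1}\frac{S(M)}{(1+M/N)^3}.
\]
This is $o(1)$ in general and $O(N^{-1/2})$ in the second case. Differentiating in $x$ or $y$ multiplies the $n$-th term by $2\pi ik$ or $2\pi i(kn+l)$. In the second case the same argument, applied also to $t\phi(t)$, bounds the $C^1$ norm by $CN^{1/2}$. Interpolation finishes the proof.
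\end{proof}

\section{Choice of parameters and proofs of Theorems \ref{thm:main} and \ref{thm:main2}}\label{sec:parameters}

It remains to choose $\beta$ and $\kappa$. The function $\beta$ selects the energies. The function $\kappa$ assigns a coupling to each of them, and this is what allows one $f$ to serve many couplings.

\subsection{Proof of Theorem \ref{thm:main}}
Let $\alpha=2/(s-2)\in(0,1)$. By Lemma~\ref{lm:weyl} we can fix $N$ so that $\chi_N(T)g$ has norm less than $\delta/2$, in $L^\infty$ or in $C^\gamma$ as appropriate. Put $\beta=1-\chi_N$. This function vanishes on
\[
J=[\theta_0-N^{-1},\theta_0+N^{-1}]\subset(0,\pi).
\]

Choose bump functions $\phi_0,\phi_1,\dots$ with disjoint supports in the interior of $J$, such that $\phi_j=1$ on some nonempty open interval $J_j$. Let $\kappa^{(j)}\in\mathcal G_\alpha$ be the odd function that equals $\phi_j(\theta)/(2\sin(\theta/2))$ on $(0,\pi)$. Choose $1=t_0>t_1>\cdots\to0$ decreasing so fast that $\kappa=\sum_jt_j\kappa^{(j)}$ converges in $\mathcal G_\alpha$.

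Define $f$ by \eqref{eq:deff}. By Lemma~\ref{lm:gevrey}, $f\in G^s(\T^2)$. For small $\lambda_0$ it is within $\delta/2$ of $\beta(T)g=g-\chi_N(T)g$, and hence within $\delta$ of $g$.

Since $\Phi$ commutes with the shift, $\Phi(u(p))_n=\lambda_0f(T^np)$. By Proposition~\ref{prop:main}(ii), the cocycle of $f$ is bounded at
\[
\lambda=\lambda_0\sum_jt_j\phi_j(\theta),\qquad E=2\cos(\theta/2),
\]
for every $\theta\in J$. Part (i) follows because $\phi_0$ takes every value in $(0,1]$. Part (ii) follows with $\lambda_j=t_j\lambda_0$ and $I_j=\{2\cos(\theta/2):\theta\in J_j\}$. \qed

\subsection{Proof of Theorem \ref{thm:main2}}
Let $J\subset(0,\pi)$ be the compact interval on which $2\cos(\theta/2)\in\bar I$. Choose an odd $\kappa\in\mathcal G_\alpha$ with $2\kappa(\theta)\sin(\theta/2)=1$ on $J$. Let $\beta\not\equiv0$ be an even bump function supported in a small arc around $\pi$, so that $\beta=0$ on $J\cup\{0\}$.

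The system is aperiodic, so by Rokhlin's lemma the spectrum of $g\mapsto g\circ T$ on $L^2(\mu)$ is the whole unit circle. Thus $\beta(T)\ne0$, and there is a real $g\in C(X)$ with $\|g\|_\infty=1$ and $\beta(T)g\ne0$ in $L^2(\mu)$. The function $\beta(T)g$ has mean zero because $\beta(0)=0$. Put
\[
f(p)=\Phi\big((\eps g(T^np))_{n\in\Z}\big)_0 .
\]
By Proposition~\ref{prop:main}, $f$ is continuous, $\|f-\eps\beta(T)g\|_\infty\le C\eps^2$, and the cocycle is bounded at $(1,E)$ for $E\in I$. For small $\eps$, we have $\|f\|_\infty<\delta$ and $f$ is not a.e.\ constant.

For the skew shift take $\alpha=2/(s-2)$ and $g=\cos(2\pi x)$. The proof of Lemma~\ref{lm:gevrey} gives $f\in G^s(\T^2)$. Moreover $\hat f(1,0)=\frac12\eps\hat\beta(0)+O(\eps^2)\ne0$. \qed

\section{Complex phases and proof of Theorem \ref{thm:main3}}\label{sec:rigidity}

Throughout this section $T$ is the skew shift, and $f$ is a real trigonometric polynomial with $\partial_xf\not\equiv0$. We absorb $\lambda$ into $f$. Assume, for contradiction, that $L=0$ a.e.\ on a bounded open interval $I$. Fix $E_0\in I$ and write $M_n(p)$ for the transfer matrices at $E_0$. For $n<0$ put $M_n(p)=M_{-n}(T^np)^{-1}$.

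Following \cite{Her,Av2}, we consider the complexified exponents
\[
L_t=\lim_{n\to\infty}\frac1n\int_{\T^2}\log\|M_n(x+it,y)\|\,dx\,dy .
\]
The function $t\mapsto L_t$ is finite, nonnegative, even and convex. Write $f=\sum_{|k|\le d}f_k(y)e^{2\pi ikx}$ with $d\ge1$ and $f_d\not\equiv0$. The matrix $z^{dn}M_n$ is a polynomial in $z=e^{2\pi ix}$, and the sub-mean value inequality at $z=0$ gives Herman's bound
\begin{equation}\label{eq:herman}
L_t\ge2\pi d|t|+\int_\T\log|f_d(y)|\,dy .
\end{equation}
We will contradict this by showing that $L_t$ vanishes identically.

\subsection{An invariant quadratic form}
For $\Im E>0$ let $m(E,p)=\langle\delta_1,(H_p^+-E)^{-1}\delta_1\rangle$, where $H_p^+$ is the restriction of the operator to $\ell^2(\{1,2,\dots\})$. We use one standard consequence of Kotani theory \cite{Ko,S1}, see also \cite{PR}. Since $L=0$ a.e.\ on $I$, for a.e.\ $p$ the function $m(\cdot,p)$ extends holomorphically to $\Omega=(\C\setminus\R)\cup I$, with values in the upper half-plane $\C^+$.

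Write $m(p)=m(E_0,p)$ and $\zeta=(-m,1)^{\mathsf T}$. The Riccati equation for $m$ persists under analytic continuation. It says that
\begin{equation}\label{eq:zeta}
M_1\zeta=-m\cdot\zeta\circ T,\qquad\text{and hence}\qquad\Im m\circ T=|m|^{-2}\Im m .
\end{equation}
So the real symmetric matrix $Q=\Re(\zeta\bar\zeta^{\mathsf T})/\Im m$ satisfies
\begin{equation}\label{eq:Q}
\det Q=1,\qquad M_nQM_n^{\mathsf T}=Q\circ T^n .
\end{equation}
Define the tubes $\mathcal T_N(\tau)=\{(x,y)\in(\C/\Z)^2:|\Im x|+N|\Im y|\le\tau\}$.

\begin{lm}\label{lm:Q}
There are $\tau,c_1,C>0$ and, for all large $N$, holomorphic matrix functions $Q_N$ on $\mathcal T_N(\tau)$ such that $\|Q_N\|\le C$ there, and $\|Q_N-Q\|\le Ce^{-c_1N}$ a.e.\ on $\T^2$. Moreover, for some $c>0$,
\begin{equation}\label{eq:G2}
|\hat m(k,l)|+\|\hat Q(k,l)\|\le C\exp\big(-c(|k|+|l|^{1/2})\big).
\end{equation}
\end{lm}

\begin{proof}
There is $K\ge1$, independent of $N$, such that $|f(T^np)|\le K$ for $1\le n\le N$ and $p\in\mathcal T_N(1)$. Put $R=4(K+2)$. Let $\varphi$ map the unit disk conformally onto $\Omega$, with $\varphi(0)=iR$, and let $z_0=\varphi^{-1}(E_0)$. Expand
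\[
m(\varphi(z),p)=\sum_{k\ge0}q_k(p)z^k .
\]
The values $q_0(p)=m(iR,p)$ lie in a compact subset of $\C^+$. By Carath\'eodory's inequality, $|q_k|\le C$. By the Schwarz--Pick lemma, the values $m(p)$ also lie in a compact subset of $\C^+$.

Define $m^{(N)}(E,p)$ like $m(E,p)$, using the restriction of the operator to $\{1,\dots,N\}$. Let $|E-iR|\le R/2$. The Neumann series shows that $|m^{(N)}|\le1$ on $\mathcal T_N(1)$, and that $|m^{(N)}-m|\le C2^{-N}$ on $\T^2$. Let $q_k^{(N)}$ be the Taylor coefficients of $m^{(N)}(\varphi(z),p)$. For some fixed $r\in(0,1)$, Cauchy's estimates give
\[
|q_k^{(N)}|\le r^{-k}\ \text{ on }\mathcal T_N(1),\qquad|q_k^{(N)}-q_k|\le Cr^{-k}2^{-N}\ \text{ on }\T^2 .
\]
Define $\nu$ by $r^{-\nu}=\sqrt2$. For $k\le\nu N$ we then have $|q_k^{(N)}|\le C$ on $\T^2$. By the three lines theorem, $|q_k^{(N)}|\le Cr^{-\tau'k}$ on $\mathcal T_N(\tau')$ for $0<\tau'<1$. Fix $\tau'$ with $r^{-\tau'}|z_0|<1$. The functions
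\[
m_N=\sum_{k\le\nu N}q_k^{(N)}z_0^k
\]
are uniformly bounded on $\mathcal T_N(\tau')$, and $|m_N-m|\le Ce^{-c_1N}$ a.e.\ on $\T^2$.

We obtain $Q_N$ by replacing $m$ and $\bar m$ with $m_N(p)$ and $\overline{m_N(\bar p)}$ in the formula for $Q$. On $\mathcal T_N(\tau)$, the Schwarz lemma gives $|m_N(p)-m_N(\Re p)|\le C\tau/\tau'$. So for small $\tau$ and large $N$ the denominator of $Q_N$ stays away from zero. This proves the first claim. A shift of contours gives
\[
|\hat m(k,l)|+\|\hat Q(k,l)\|\le Ce^{-c_1N}+Ce^{-\pi\tau(|k|+|l|/N)} .
\]
Taking $N$ comparable to $|k|+|l|^{1/2}$ proves \eqref{eq:G2}.
\end{proof}

In particular, we may take $m$ and $Q$ continuous, so that \eqref{eq:zeta} and \eqref{eq:Q} hold everywhere. By \eqref{eq:Q}, the matrices $M_n$ are uniformly bounded on $\T^2$.

\begin{lm}\label{lm:flat}
If $\sum_{k,l}\|\hat Q(k,l)\|e^{2\pi r|k|}<\infty$ for some $r>0$, then $L_t=0$ for $|t|<r$.
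\end{lm}

\begin{proof}
The function $Q$ extends continuously to $\{|\Im x|<r\}\times\T$, holomorphically in $x$, and \eqref{eq:Q} persists. Let $\mathsf J=\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$. The matrix $Q\mathsf J$ has trace $0$ and determinant $1$. Hence $P^\pm=\frac12(\mathrm{Id}\pm iQ\mathsf J)$ are complementary projections of rank one. By \eqref{eq:Q}, $M_nP^\pm=(P^\pm\circ T^n)M_n$.

Define $L_t^\pm$ like $L_t$, with $M_nP^\pm$ in place of $M_n$. These are the exponents along two continuous, transversal, invariant line bundles. Thus
\[
L_t^++L_t^-=0,\qquad L_t=|L_t^+| .
\]
Both $L_t^\pm$ are convex in $t$ by subharmonicity, so both are affine.

For small $|t|$, \eqref{eq:G2} shows that $m(x+it,y)$ is defined and lies in $\C^+$. The vector $\zeta$ is an eigenvector of $Q\mathsf J$, so it spans one of the two bundles. By \eqref{eq:zeta}, the exponent along it is $\int\log|m(x+it,y)|\,dx\,dy$. This integral does not depend on $t$, because $\log m$ is single-valued and holomorphic in $x$. At $t=0$ it vanishes by \eqref{eq:zeta}. Hence the affine functions $L_t^\pm$ are zero.
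\end{proof}

\subsection{Proof of Theorem \ref{thm:main3}}
Let $[-\rho,\rho]$ be the zero set of $t\mapsto L_t$. By \eqref{eq:G2} and Lemma~\ref{lm:flat} we have $\rho>0$, and by \eqref{eq:herman} we have $\rho<\infty$. By convexity, $L_t\le C(|t|-\rho)$ for $\rho\le|t|\le\rho+2$. We now use the shear to extend $Q$ beyond the strip $|\Im x|\le\rho$.

Let $0<\delta<1$, to be fixed below. Let $t=\pm(\rho+\delta)$ and $\eta=\pm\tau/(2N)$, with independent signs. If $\Im p=(t,\eta)$, then $\Im T^ip=(t+i\eta,\eta)$ for every integer $i$. Choose $j\in\Z$ with $|t+j\eta|\le|\eta|/2$. Then $|j|\le CN$ and $T^jp\in\mathcal T_N(\tau)$. We claim that
\begin{equation}\label{eq:transport}
\sup_{\Im p=(t,\eta)}\log\|M_j(p)\|\le C\delta^2N+o(N)\qquad(N\to\infty),
\end{equation}
with $C$ independent of $\delta$.

To see this, fix $\epsilon>0$. By unique ergodicity and the uniform subadditive theorem \cite{Fu}, for each $t'$ there is $n$ such that $\log\|M_n\|<n(L_{t'}+\epsilon)$ on the torus $\Im p=(t',0)$. By continuity, the same $n$ satisfies $\log\|M_n(p)\|<n(L_{\Im x}+\epsilon)$ whenever $\Im p$ is near $(t',0)$. Finitely many such neighborhoods cover $[-\rho-2,\rho+2]\times\{0\}$. Cut the orbit segment between $p$ and $T^jp$ into blocks of the corresponding lengths. For large $N$ this gives
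\[
\log\|M_j(p)\|\le\sum_{i}(L_{t+i\eta}+2\epsilon)+C_\epsilon ,
\]
where the integer $i$ runs between $0$ and $j$. At most $\delta/|\eta|+1$ of the terms $L_{t+i\eta}$ are nonzero, and each is at most $C\delta$. This proves \eqref{eq:transport}.

The function
\[
\tilde Q=M_j^{-1}\,(Q_N\circ T^j)\,(M_j^{-1})^{\mathsf T}
\]
is holomorphic on the convex tube $T^{-j}\mathcal T_N(\tau)$. This tube contains both $\T^2$ and the torus $\Im p=(t,\eta)$. On the first we have $\|\tilde Q-Q\|\le Ce^{-c_1N}$, by \eqref{eq:Q} and the boundedness of $M_j$. On the second, \eqref{eq:transport} gives $\|\tilde Q\|\le\exp(C_1\delta^2N)$ for $N\ge N_0(\delta)$, with $C_1$ independent of $\delta$.

Given $(k,l)$, choose the signs so that $kt\le0$ and $l\eta\le0$. Shifting the contour for $\tilde Q$, we obtain
\[
\|\hat Q(k,l)\|\le Ce^{-c_1N}+\exp\big(C_1\delta^2N-2\pi(\rho+\delta)|k|\big).
\]
Take $N=C_2|k|$ with $C_2=\lceil2\pi(\rho+1)/c_1\rceil$, and fix $\delta$ so that $C_1C_2\delta\le\pi$. Then
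\[
\|\hat Q(k,l)\|\le C\exp\big(-2\pi(\rho+\delta/2)|k|\big)\qquad\text{for all }k,l.
\]
A weighted geometric mean of this bound and \eqref{eq:G2} verifies the hypothesis of Lemma~\ref{lm:flat} with $r=\rho+\delta/4$. This contradicts the definition of $\rho$. \qed

\end{document}
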